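# The averaged uniform boundedness conjecture and the sparsity of points of small canonical height

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Olechnowicz's Averaged Uniform Boundedness Conjecture: the average number of rational preperiodic points of degree $d$ endomorphisms of $\mathbb P^N$, over all number fields of degree at most $D$, is finite. We also prove his Strong Zero-Density Conjecture, with the optimal exponent. The same method shows that the Morton–Silverman and dynamical Lang conjectures on $\mathbb P^1$, the Lang–Silverman conjecture, and the torsion conjecture for simple abelian varieties hold outside $O(B^\varepsilon)$ isomorphism classes of height at most $B$, with constants depending on $\varepsilon$.

## 1. Introduction

Let $H$ be the absolute multiplicative Weil height and $h=\log H$. Let $\mathrm{End}_d^N$ be the space of endomorphisms of $\mathbb P^N$ of degree $d\ge2$. It is the complement of the resultant hypersurface in a projective space. For $B\ge3$, put
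$$\mathcal E(D,B)=\{f\in \mathrm{End}_d^N(\overline{\mathbb Q}) : [\mathbb Q(f):\mathbb Q]\le D,\ H(f)\le B\}.$$
Let $p_D(f)$ be the number of preperiodic points of $f$ of degree at most $D$ over $\mathbb Q$.

Morton and Silverman [MS] conjectured that $\#\mathrm{PrePer}(f,\mathbb Q(f))$ is bounded on $\mathcal E(D,B)$ independently of $B$. Olechnowicz's *Averaged Uniform Boundedness Conjecture* [Ol] asserts that its average over $\mathcal E(D,B)$ is bounded. He observes that this follows from the Morton–Silverman conjecture and that "nothing else is known".

### Previous results

- For $N=1$, Yap [Ya] bounds the number of rational preperiodic points in terms of the number of bad places, extending Benedetto's theorem for polynomials. Uniform boundedness is known for polynomials under a generalized $abc$ conjecture (Looper [Lo]). R. Zhang [RZ] recently treated $z^d+c$, $d\ge4$, unconditionally.
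- Le Boudec and Mavraki [LM] computed the average for a normal form of degree $d$ polynomials over $\mathbb Q$.
- For one-parameter families on $\mathbb P^1$, Olechnowicz [Ol] showed that the parameters with extra preperiodic points have density zero. He obtained a power saving, and the average, only for special families.
- For elliptic families over $\mathbb Q(T_1,\dots,T_m)$, Wong [Wo] proved a Lang-type height bound for a positive proportion of fibres. Density one results with explicit constants are known for the family of all elliptic curves over $\mathbb Q$ (Le Boudec [LB]) and for odd hyperelliptic Jacobians (Laga–Thorne [LT]).
- The torsion and Lang–Silverman conjectures are known over complex function fields (Looper–Yap [LY]), and over number fields under a Szpiro-type conjecture (Gao–Gu [GG]). Memariansorkhabi [Me] proved sparsity of rational points on torsion level covers of Hilbert modular varieties.

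### New results

**Theorem A.** *For all $N,D,k\ge1$ and $d\ge2$,*
$$\sum_{f\in\mathcal E(D,B)}p_D(f)^k\ll_{N,d,D,k}\#\mathcal E(D,B).$$
*In particular, the Averaged Uniform Boundedness Conjecture is true.*

**Theorem B.** *Fix $D\ge1$ and $\varepsilon>0$.*

1. *Given $N,d$, there are $M$ and $c>0$ such that every $f\in\mathcal E(D,B)$ outside $O(B^\varepsilon)$ geometric conjugacy classes has the following property. If $x$ has degree at most $D$ and $\hat h_f(x)\le c\log B$, then the forward orbit of $x$ lies on a hypersurface of degree $M$.*
2. *Given $g$, there are $M$ and $c>0$ with the following property. Consider principally polarized abelian varieties $A/F$ of dimension $g$, with $[F:\mathbb Q]\le D$ and stable Faltings height at most $\log B$. Outside $O(B^\varepsilon)$ geometric isomorphism classes:*
   - *$\hat h(P)>c\log B$ whenever $P\in A(F)$ generates a Zariski dense subgroup;*
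   - *if $A$ is geometrically simple, every point of $A(F)_{\rm tors}$ has order at most $M$.*

For $N=1$, part 1 says that each $x$ either has an orbit of size at most $M$ or satisfies $\hat h_f(x)>c\max(1,h(f))$. These are the conclusions of the Morton–Silverman and dynamical Lang conjectures.

**Theorem C.** *Let $K$ be a number field of degree $a$. Consider the $\asymp B^{a(m+1)}$ points $t\in\mathbb P^m(K)$ with $H(t)\le B$.*

1. *Let $f\in\mathrm{End}_d^N(K(\mathbb P^m))$. The specialization map*
$$\mathrm{PrePer}(f,K(\mathbb P^m))\to\mathrm{PrePer}(f_t,K)$$
*is bijective for all but $O(B^{a(m+1/2)}\log B)$ values of $t$, and for all but $O(B^a)$ values if $m=1$. The average of $\#\mathrm{PrePer}(f_t,K)^k$, over the $t$ with $f_t\in\mathrm{End}_d^N$, is*
$$\#\mathrm{PrePer}(f,K(\mathbb P^m))^k+O(B^{-a/2+\varepsilon}).$$
2. *Let $A/K(\mathbb P^m)$ be an abelian variety with a symmetric ample line bundle. Suppose that, geometrically, $A$ has no nonzero constant isogeny factor. For each $\varepsilon>0$ there is $c>0$ such that, for all but $O(B^{am+\varepsilon})$ values of $t$, every non-torsion $P\in A_t(K)$ has $\hat h(P)>c\log B$.*

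The case $N=m=1$ of part 1 proves the Strong Zero-Density Conjecture of [Ol]. The bound $O(B^a)$ was derived there from the full Morton–Silverman conjecture, and it is attained by $z^2+t$.

The constants $M$ and $c$ are not explicit. In particular, we do not recover the constants of [LB, LT].

### Method

Wong's paper uses two tools that are central here. Tate's telescoping argument compares canonical and Weil heights with an error linear in $h(t)$. Heath-Brown's determinant method shows that parameters with a bad discriminant are rare.

We apply the determinant method to the orbit instead of the discriminant. If $\hat h_t(x)$ is small enough, the triple $(t,x,f_t^n(x))$ has height at most $B^{C}$, with $C$ **independent of $n$**. Such triples are covered by $O(B^\varepsilon)$ varieties whose degree is also bounded independently of $n$. For large $n$, this forces those varieties to have geometric canonical height zero.

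The idea of iterating the determinant method after making degrees large comes from Ellenberg–Lawrence–Venkatesh [ELV] and Brunebarbe–Maculan [BM]. They use étale covers where we use graphs of iterates.

Theorem A needs a further argument when $D\ge\dim\mathrm{End}_d^N$, because points of degree $D$ then accumulate on rational lines.

### Conventions

We fix $\overline{\mathbb Q}\subset\mathbb C$. In §§2–5, degrees of algebraic points are taken over a fixed number field $K$. A *rational* linear space is one defined over $\mathbb Q$.

The degree of a locally closed subset of a product of projective spaces is the sum of the degrees of the components of its closure in the Segre embedding. We use three standard facts:

- $\deg(V\cap W)\le\deg V\deg W$;
- projection to some of the factors does not increase degree;
- a proper closed subset of degree at most $\Delta$ of a projective space lies in a hypersurface of degree at most $\Delta$.

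## 2. Families and heights

A *family* over $K$ consists of:

- a base $S=\overline S\setminus\{R=0\}$, where $\overline S\subset\mathbb P^m$ is closed and $R$ is a form of positive degree;
- a closed subvariety $X\subset S\times\mathbb P^r$;
- a morphism $\Phi:X\to X$, $(t,x)\mapsto(t,\Phi_t(x))$, where $\Phi_t$ is given by bihomogeneous forms $F_0,\dots,F_r$ of a common bidegree, of degree $d\ge2$ in $x$, with no common zero on $X$.

The universal endomorphism over $\mathrm{End}_d^N$ is a family. So is any endomorphism of $\mathbb P^N$ of degree $d$ over $K(\mathbb P^m)$, after shrinking the base.

An abelian scheme with a symmetric relatively ample bundle $L$ also gives a family after shrinking the base, with $\Phi=[2]$. Indeed, $L^3$ embeds the generic fibre projectively normally, so $[2]$ is given by quartic forms.

Let $\overline X$ be the closure of $X$. The Nullstellensatz gives bihomogeneous identities
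$$(R(t)x_i)^e=\sum_jG_{ij}(t,x)F_j(t,x)\quad\text{on }\overline X.$$
Estimate these at every place and eliminate $R(t)$ by the product formula. Together with the trivial upper bound, this gives
$$|h(\Phi_t(x))-d\,h(x)|\le C_0(h(t)+1).$$
By telescoping, as in [CS] and [Wo, §3], the canonical height $\hat h_t=\lim d^{-j}h\circ\Phi_t^j$ satisfies
$$|h(\Phi_t^j(x))-d^j\hat h_t(x)|\le C_0(h(t)+1)\qquad(j\ge0).\tag{1}$$

A *curve* will mean an integral closed curve $C\subset X_{\mathbb C}$. On its smooth projective model, let $\delta_S(C)$ and $\delta_j(C)$ be the degrees of the pullbacks of $\mathcal O(1)$ by $t$ and by $\Phi_t^j(x)$. The same argument over $\mathbb C(C)$ shows that $\hat h(C)=\lim d^{-j}\delta_j(C)$ exists and that
$$|\delta_j(C)-d^j\hat h(C)|\le C_0\delta_S(C)\le C_0\deg C.\tag{2}$$
We call $\hat h(C)$ the *height* of $C$.

Part (a) of the next lemma is a variant of the gap theorem of Y. Zhang [YZ].

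**Lemma 1.** *Fix $\Delta\ge1$.*

*(a) There is $\gamma>0$ such that every curve of degree at most $\Delta$ has height $0$ or height at least $\gamma$.*

*(b) Let $\mu$ be a morphism from $S$ to a variety, and let $Z_1\subset Z_2\subset\cdots$ be closed subsets of $X_{\mathbb C}$. Suppose that*

> $(*)$ *every curve of height zero on which $\mu$ is nonconstant lies in some $Z_M$.*

*Then a single $M$ works for all such curves of degree at most $\Delta$.*

*Proof.* Curves of degree at most $\Delta$ form a bounded family. Normalize geometric generic fibres, spread out, and use Noetherian induction. This gives finitely many smooth projective families of connected curves $\mathcal C\to T$, with $T$ irreducible, and morphisms $\mathcal C\to\overline X_{\mathbb C}$. Their fibres are the smooth projective models of exactly the curves in question.

On $\mathcal C$, the map $\Phi_t^j(x)$ is given by sections of a line bundle. Their common zero scheme contains no fibre, so it is finite over $T$. The value of $\delta_j$ on a fibre is the degree of the bundle minus the length of the corresponding fibre of this zero scheme. Hence $\delta_j$ is lower semicontinuous on $T$.

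Suppose some fibre has positive height. Then $\delta_j\ge C_0\Delta+1$ on that fibre for some $j$. The same inequality holds on a dense open subset of $T$, and there $\hat h\ge d^{-j}$ by (2). By Noetherian induction, we may therefore assume that on each $T$ the height is either identically zero or bounded away from zero. This proves (a).

Now take a $T$ on which the height vanishes. The locus where $\mu$ is constant on the curve is closed, as is the locus where the curve lies in $Z_M$. Indeed, their complements are images of open subsets under the flat maps $\mathcal C\times_T\mathcal C\to T$ and $\mathcal C\to T$. By $(*)$, these countably many closed sets cover $T(\mathbb C)$. One of them must equal $T$, which proves (b). ∎

## 3. Covering the small points

We use Broberg's form [Br] of the determinant method; see also [ELV, §2].

> Let $W\subset\mathbb P^\nu_K$ be integral, of dimension $s\ge1$ and degree $e$, and let $\eta>0$. The $K$-points of $W$ of height at most $B$ lie on $O(B^{[K:\mathbb Q](s+1)e^{-1/s}+\eta})$ hypersurfaces over $K$ of degree $O(1)$, none containing $W$. The implied constants depend only on $K,\nu,e,\eta$.

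**Lemma 2.** *Given $K,s,D,\varepsilon$, there is $\Delta$ with the following property. Let $W\subset\mathbb P^\nu_K$ be closed of dimension at most $s$. Then the points of $W$ of degree at most $D$ and height at most $B$ lie on $O(B^\varepsilon)$ integral closed $K$-subvarieties of $W$ of degree at most $\Delta$. The implied constant depends only on $K,s,D,\varepsilon,\nu$ and $\deg W$.*

The essential point is that $\Delta$ does not depend on $\deg W$.

*Proof.* We may assume $s\ge1$. First let $D=1$. Choose $\Delta$ so that $[K:\mathbb Q](j+1)\Delta^{-1/j}<\varepsilon/s$ for $1\le j\le s$.

Replace each positive-dimensional component of degree greater than $\Delta$ by the components of its intersections with Broberg's hypersurfaces. This produces $O(B^{\varepsilon/s})$ varieties of smaller dimension and of degree $O(1)$. Repeat at most $s$ times, and then discard closed points that are not $K$-rational.

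Now consider points of degree $e\le D$. Let
$$q:(\mathbb P^\nu)^e\to\mathbb P(\mathrm{Sym}^eK^{\nu+1})$$
be multiplication of linear forms. It is finite, its nonempty fibres are the orbits of the symmetric group, and $q^*\mathcal O(1)=\mathcal O(1,\dots,1)$.

A point of $W$ of degree $e$, together with its conjugates, gives a $K$-point of $q(W^e)$ of height $O(B^e)$. By the first case, these points lie on $O(B^\varepsilon)$ subvarieties $U\subset q(W^e)$ of degree at most $\Delta'=\Delta'(K,s,D,\varepsilon)$. We have $q^{-1}(U)\subset W^e$, and $\deg q^{-1}(U)\le e!\,\Delta'$ by the projection formula. Project the components of $q^{-1}(U)$ to the first factor. ∎

For a family, write
$$\iota_n(t,x)=(t,x,\Phi_t^n(x)).$$
For a linear space $\Lambda\subset\mathbb P^m$, let $X_\Lambda$ be the part of $X$ lying over $\Lambda$.

**Proposition 3.** *Given a family, $D$ and $\varepsilon$, there are $\Delta,n$ and $c>0$ with the following property. For a rational linear space $\Lambda$, let $\Sigma(\Lambda,B)$ be the set of $(t,x)\in X_\Lambda(\overline{\mathbb Q})$ such that $t$ and $x$ have degree at most $D$ and*
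$$H(t)\le B,\qquad \hat h_t(x)\le c\log B.$$
*Then $\Sigma(\Lambda,B)$ is covered by $O(B^\varepsilon)$ integral closed $K$-subvarieties $V\subset X_\Lambda$ with $\deg\iota_n(V)\le\Delta$. The implied constant is independent of $\Lambda$. Moreover:*

*(i) every geometric fibre of $V\to S$ has at most $\Delta$ points;*

*(ii) every curve $C$ with $\deg\iota_n(C)\le\Delta$ has height zero.*

*Proof.* We choose the constants in the following order.

1. Put $C_1=2+4C_0$.
2. Take $\Delta$ from Lemma 2 for the data $K,\dim X,D^2,\varepsilon/C_1$.
3. Take $\gamma$ from Lemma 1(a).
4. Choose $n$ with $d^n>\Delta$ and $d^n\gamma>(C_0+1)\Delta$.
5. Put $c=1/(1+d^n)$.

For $(t,x)\in\Sigma(\Lambda,B)$, inequality (1) gives
$$h(\iota_n(t,x))\le\log B+(1+d^n)c\log B+2C_0(\log B+1)\le C_1\log B.$$
Apply Lemma 2 to $\overline{\iota_n(X)}\cap(\Lambda\times\mathbb P^r\times\mathbb P^r)$. This is a linear section of $\overline{\iota_n(X)}$, so its degree is bounded independently of $\Lambda$. Pulling back by $\iota_n$ gives the varieties $V$.

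Each fibre of $\iota_n(V)\to S$ is a linear section, so it has degree at most $\Delta$. The Segre bundle restricts to $\mathcal O(1+d^n)$ on $X_t$. A positive-dimensional fibre would therefore have degree greater than $d^n>\Delta$. This proves (i).

If $\deg\iota_n(C)\le\Delta$ and $\hat h(C)>0$, then (2) gives
$$\Delta\ge\delta_n(C)\ge d^n\gamma-C_0\Delta>\Delta,$$
a contradiction. This proves (ii). ∎

Take $\Lambda=\mathbb P^m$ and $B=3H(t)$. Then (i) gives a pointwise bound for the number $p_D(t)$ of preperiodic points of $\Phi_t$ of degree at most $D$:
$$p_D(t)\ll_{D,\varepsilon}H(t)^\varepsilon\qquad\text{for all }t\text{ of degree at most }D.\tag{3}$$

Let $V'$ be a geometric component of one of the $V$, of dimension $s\ge1$. A *test curve* on $V'$ is the pullback of the section of $\iota_n(V')$ by $s-1$ general hyperplanes. It is integral by Bertini's theorem. It has degree at most $\Delta$, and it has height zero by (ii).

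## 4. Proof of Theorem B

**Proposition 4.** *Suppose $\mu$ and $(Z_M)$ satisfy $(*)$. Given $D$ and $\varepsilon$, there are $M$ and $c>0$ such that $\mu$ takes $O(B^\varepsilon)$ values on $\Sigma(\mathbb P^m,B)\setminus Z_M$.*

*Proof.* Apply Proposition 3, and take $M$ from Lemma 1(b). There are $O(B^\varepsilon)$ geometric components $V'$. If $\mu$ is constant on $V'$, then $V'$ contributes one value. Otherwise $\mu$ is nonconstant on a general test curve, so that curve lies in $Z_M$. Such curves sweep out a dense subset of $V'$, so $V'\subset Z_M$. ∎

*Proof of B(1).* Let $\mu$ be the geometric quotient of $\mathrm{End}_d^N$ by conjugation [Le]. Let $Z_M$ be the set of $(f,x)$ such that the orbit of $x$ lies on a hypersurface of degree $M$. It is closed, being defined by a rank condition on the values of the degree $M$ monomials along the orbit.

Gauthier and Vigny [GV, Theorem A] proved the following; the case $N=1$ is due to Baker.

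> If $f$ is a non-isotrivial endomorphism of $\mathbb P^N$ of degree at least $2$ over a complex function field, then an iterate of $f$ maps all rational points of canonical height zero into a proper $f$-invariant closed subset.

In particular, the orbit of such a point lies on a hypersurface. Applied over $\mathbb C(C)$, this gives $(*)$. Proposition 4 completes the proof. ∎

For abelian varieties we use the Lang–Néron theorem in the following form [La, Ch. 6, Theorem 5.4].

> Over the function field of a normal projective complex variety, a point has Néron–Tate height zero, for a symmetric ample bundle, only if a nonzero multiple of it comes from the constant trace.

*Proof of B(2).* Work over $K=\mathbb Q(\zeta_3)$. Embed the fine moduli space $\mathcal A_{g,3}$ in projective space through its Satake compactification. Faltings' height comparison [FC, V.4] gives
$$h(t)\ll\max(1,h_{\rm Fal}(A_t)).$$
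Adding a level structure requires a field extension of degree bounded in terms of $g$. So the varieties in the statement give points $t$ of bounded degree and of height $B^{O(1)}$.

By Noetherian induction, $\mathcal A_{g,3}$ has a finite stratification such that the universal abelian scheme is a family over each stratum $S$. We use a symmetric bundle representing a fixed multiple of the polarization. Fix a stratum and let $\mu$ be the identity of $S$.

Call an integral closed $K$-subvariety $W\subset X$ *degenerate* if its geometric generic point is killed by a nonzero endomorphism $\alpha_W$ of the corresponding abelian variety. There are countably many degenerate subvarieties. Enumerate them and let $Z_M$ be the union of the first $M$.

We verify $(*)$. Let $C$ be a curve of height zero with nonconstant image in $S$. The constant trace does not surject onto the abelian variety over $\mathbb C(C)$, since an isogeny class gives only countably many moduli points. By Lang–Néron and Poincaré reducibility, a nonzero endomorphism kills the tautological point. Endomorphism rings do not change under extensions of algebraically closed fields. Hence the $K$-Zariski closure of $C$ is degenerate, and $(*)$ holds.

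By Proposition 4, it remains to consider algebraic points $(t,P)$ on finitely many degenerate $W$. Specialize $\alpha_W$ along a discrete valuation ring centred at $(t,P)$. Endomorphisms of abelian schemes extend over such a ring, and their action on Tate modules is preserved. We obtain a nonzero geometric endomorphism of $A_t$ that kills $P$ and has the same degree as $\alpha_W$.

Thus $\mathbb ZP$ is not Zariski dense. If $A_t$ is geometrically simple, the endomorphism is an isogeny, so $P$ has order at most $\deg\alpha_W$. ∎

## 5. Preperiodic multisections and Theorem C

In this section $\overline S=\mathbb P^m$, and $\Lambda$ is a rational linear space of positive dimension that meets $S$. Let $\|\Lambda\|$ be the least $T$ such that $\Lambda$ is spanned by integer vectors of length at most $T$.

A *preperiodic multisection* over $\Lambda$ is an integral closed $K$-subvariety $V\subset X_\Lambda$ that dominates $\Lambda$ and on which $\Phi^i=\Phi^j$ for some $i<j$.

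Its fibres are finite, because a curve in a fibre would force $d^i=d^j$. By properness and Bézout's inequality, each fibre over $\Lambda\cap S$ has between $1$ and $\deg V$ geometric points.

**Proposition 5.** *The following hold with constants independent of $\Lambda$.*

*(a) For all $\Delta$ and $\varepsilon$, there are $O(\|\Lambda\|^\varepsilon)$ preperiodic multisections over $\Lambda$ of degree at most $\Delta$.*

*(b) Given $D$ and $\varepsilon$, there is $\Delta$ with the following property. For each $B$ there are $O(B^\varepsilon)$ hypersurfaces of $\Lambda$ of degree $O(1)$ such that, if $t\in\Lambda\cap S$ avoids them and has degree at most $D$ and height at most $B$, then every preperiodic point of $\Phi_t$ of degree at most $D$ lies on a preperiodic multisection of degree at most $\Delta$. In particular, $p_D(t)\ll\|\Lambda\|^\varepsilon$ for these $t$.*

*Proof.* (a) Take $\rho$ distinct such multisections. Their pairwise intersections have dimension less than $\dim\Lambda$. So the projections of these intersections, together with $\Lambda\setminus S$, lie in a hypersurface of $\Lambda$ of degree $O(\rho^2)$.

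A nonzero polynomial of degree $e$ does not vanish at all integer points with coordinates in $[0,e]$. Hence some $t\in\Lambda(\mathbb Q)$ with $H(t)\ll\rho^2\|\Lambda\|$ avoids this hypersurface.

Above $t$ we obtain $\rho$ distinct preperiodic points of degree at most $\Delta$. By (3),
$$\rho\ll_{\Delta,\eta}(\rho^2\|\Lambda\|)^\eta$$
for every $\eta>0$. Taking $\eta$ small proves (a).

(b) Use the covering from Proposition 3. A variety $V$ that does not dominate $\Lambda$ projects into a hypersurface of degree at most $\Delta$.

Suppose that $V$ dominates $\Lambda$ but is not a preperiodic multisection. Let $V'$ be a geometric component. By (i), $\dim V'=\dim\Lambda$.

The set $\Omega$ of preperiodic points in $V'\cap\Sigma(\Lambda,B)$ is finite by Northcott's theorem. So there are $i<j$ with $\Phi^i=\Phi^j$ on $\Omega$. The geometric components of $V$ are conjugate, so $\Phi^i\ne\Phi^j$ on $V'$. For general linear forms $l_0,l_1$, the function
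$$u=\frac{l_1}{l_0}(\Phi_t^i(x))-\frac{l_1}{l_0}(\Phi_t^j(x))$$
is nonzero on $V'$, is regular on an open set containing $\Omega$, and vanishes on $\Omega$.

Let $Z$ be its zero locus in that open set. It is empty or of pure codimension one. A general test curve $C$ meets $Z$ in $\deg\iota_n(Z)$ points, and $u|_C\ne0$. Since $\hat h(C)=0$, inequality (2) gives
$$\deg\iota_n(Z)\le\delta_i(C)+\delta_j(C)\le2C_0\Delta.$$
This bound does not depend on $i$ or $j$. Thus $\Omega$ projects into a hypersurface of $\Lambda$ of bounded degree.

The last assertion of (b) follows from (a). ∎

We will count points on hypersurfaces by projection.

**Projection remark.** Let $W\subset\mathbb P^m_{\mathbb C}$ be a hypersurface of bounded degree. There are $m+1$ rational points of bounded height that span $\mathbb P^m$ and lie off $W$, because these conditions amount to the nonvanishing of a polynomial of bounded degree. Projection from any of them maps $W$ to $\mathbb P^{m-1}$ with fibres of bounded size. It increases heights by at most a bounded factor.

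By Schanuel's theorem, $W$ therefore has $O(B^{[K:\mathbb Q]m})$ points over $K$ of height at most $B$. If $m=1$, it has $O(1)$ points.

*Proof of C(1).* Apply Proposition 5 with $\Lambda=\mathbb P^m$, $D=1$ and $\varepsilon$ small. Apart from $O(B^{am+\varepsilon})$ parameters, or $O(B^\varepsilon)$ if $m=1$, all $K$-rational preperiodic points lie on a fixed finite set of preperiodic multisections.

Any finite set of generic preperiodic points specializes injectively outside a hypersurface. It follows that $\mathrm{PrePer}(f,K(\mathbb P^m))$ is finite, and that specialization is injective outside a fixed hypersurface.

Multisections birational to the base correspond to generic preperiodic points. The $K$-points of the other multisections project to a thin set. A thin set has $O(B^{a(m+1/2)}\log B)$ points of height at most $B$, and $O(B^a)$ if $m=1$ [Se, §§9.7, 13.1]. This proves the first assertion. The formula for the average then follows from (3). ∎

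*Proof of C(2).* Apply Proposition 3 with $\Lambda=\mathbb P^m$. The varieties $V$ that do not dominate $\mathbb P^m$ account for $O(B^{am+\varepsilon})$ parameters.

Let $V'$ be a geometric component of a dominating $V$. Polarize the normalization of $\overline{\iota_n(V')}$ by the hyperplane class, and let $x\in A(\mathbb C(V'))$ be the tautological point. The function field height of $2^jx$ equals $\delta_j(C)$ for a general test curve $C$. By (2), it is bounded independently of $j$.

So $x$ has Néron–Tate height zero. The constant trace vanishes by hypothesis, so $x$ is torsion by Lang–Néron. Hence all points of $V'$ are torsion. ∎

## 6. Algebraic points not on rational lines

From now on $K=\mathbb Q$.

**Lemma 6.** *Let $e\ge3$. There is $\delta>0$ such that only $O(Y^{e+1-\delta})$ integral binary forms $G$ of degree $e$ have all of the following properties: $G$ is irreducible over $\mathbb Q$, its coefficients are $O(Y)$, and its root field $F$ satisfies $|\mathrm{disc}\,F|\ll Y^{2e-4}$.*

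*Proof.* Let $a_0\neq0,a_1,\dots,a_e$ be the coefficients of $G$. As a polynomial in $a_e$, the discriminant has degree $e-1$ and leading coefficient $b=\pm e^ea_0^{e-1}$.

*Small discriminant.* If $|\mathrm{disc}\,G|\le Y^{2e-3}$, then $a_e$ lies within $O(Y^{2-1/(e-1)}/|a_0|)$ of a root of this polynomial. The number of such forms is $O(Y^{e+1-1/(e-1)}\log Y)$.

The Birch–Merriman order attached to $G$ has discriminant $\mathrm{disc}\,G$ (see [BSW, §1]). So $\mathrm{disc}\,G=q^2\,\mathrm{disc}\,F$ for a positive integer $q$. For the remaining forms, $q\gg Y^{1/2}$. Put $\kappa=1/(4e)$.

*The case $\mathrm{rad}(q)>Y^\kappa$.* By Bhargava–Shankar–Wang [BSW, Theorem 5], only $O(Y^{e+1-\delta})$ forms of height $O(Y)$ have discriminant divisible by the square of a squarefree integer exceeding $Y^\kappa$. To deduce this from their statement, split the integer into its strongly and weakly dividing parts. One part exceeds $Y^{\kappa/2}$, and their three estimates all give a power saving with $M=Y^{\kappa/2}$.

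*The case $\mathrm{rad}(q)\le Y^\kappa$.* For large $Y$, the integer $q$ has a divisor in $(Y^{1/4},Y^{1/4+\kappa}]$. Its square $w$ divides $\mathrm{disc}\,G$ and satisfies
$$Y^{1/2}<w\le Y,\qquad \mathrm{rad}(w)\le Y^\kappa.$$
There are $O(Y^{\kappa+\varepsilon})$ such $w$, because $\sum_w\mathrm{rad}(w)^{-1}w^{-\varepsilon}$ converges.

Fix $w$ and $a_0,\dots,a_{e-1}$. If $p^l$ divides the discriminant, then $a_e$ is within $p$-adic distance $(p^{-l}/|b|_p)^{1/(e-1)}$ of one of $e-1$ roots. So the proportion of admissible $a_e$ modulo $w$ is
$$\ll w^\varepsilon\bigl(\gcd(b,w)/w\bigr)^{1/(e-1)}\ll w^{\varepsilon-1/(e-1)}\gcd(a_0,w).$$
The average of $\gcd(a_0,w)$ over nonzero $a_0\ll Y$ is $O(w^\varepsilon)$. This case therefore contributes $O(Y^{e+1+\kappa-1/(2e-2)+3\varepsilon})$ forms, which is a power saving. ∎

**Lemma 7.** *Consider the points $\alpha\in\mathbb P^n(\overline{\mathbb Q})$ of degree $e$ with $H(\alpha)^e\le Y$.*

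*(a) Their number is $O(Y^{\max(n,e)+1+\varepsilon})$.*

*(b) If $n<e$, there is $\delta>0$ such that only $O(Y^{e+1-\delta})$ of them lie on no rational line.*

Part (a) is known in sharper form from work of Schmidt and X. Gao [Ga]. We prove it because (b) uses the same argument.

*Proof.* We may assume $e\ge2$. Let $F=\mathbb Q(\alpha)$ and choose coordinates $\alpha_i\in F$. Put
$$\mathfrak a=\sum_i\alpha_i\mathcal O_F,\qquad r_\sigma=\max_i|\sigma\alpha_i|\quad(\sigma:F\hookrightarrow\mathbb C).$$
Then $\prod_\sigma r_\sigma\le Y\,N\mathfrak a$.

Let $\lambda_1\le\dots\le\lambda_e$ be the successive minima of $\mathfrak a$ for the norm $\|\beta\|=\max_\sigma|\sigma\beta|/r_\sigma$. Let $b_1,\dots,b_e$ be independent vectors attaining them. Rescale the coordinates so that $b_1=1$.

Let $j$ be least such that $\mathbb Q(b_1,\dots,b_j)=F$. The vectors $b_1,\dots,b_{j-1}$ lie in a proper subfield, so $j-1\le e/2$. The $\alpha_i$ have norm at most $1$ and generate $F$, so $\lambda_j\le1$. Since $N\mathfrak a\le1$ and $r_\sigma\ge1/\lambda_1$, we also have
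$$1\le r_\sigma\le Y,\qquad Y\lambda_1^e\ge1.$$

Some combination $\theta$ of $b_1,\dots,b_j$ with bounded integer coefficients generates $F$. Write $(1,\theta)=\mathfrak a\mathfrak c$ with $\mathfrak c$ an integral ideal. By Gauss's lemma,
$$G(u,v)=\frac1{N\mathfrak a}\prod_\sigma(u+\sigma(\theta)v)$$
is an integral form of content $N\mathfrak c$, irreducible over $\mathbb Q$. Its coefficient of $u^iv^{e-i}$ is $O(Y\lambda_1^i\lambda_j^{e-i})$, and $Y\lambda_1^i\lambda_j^{e-i}\ge1$.

Fix dyadic ranges for $\lambda_1$ and $\lambda_j$; there are $O(\log^2Y)$ choices. Put $Q=(\lambda_1\lambda_j)^{-e/2}$, so that $1\le Q\le Y$. Multiplying the coefficient bounds shows that there are $O((Y/Q)^{e+1})$ possible forms $G$.

Given $G$, there are at most $e$ choices of $\theta$. There are $O(Y^\varepsilon)$ choices for $\mathfrak c$ and for the dyadic ranges of the $r_\sigma$. Once these are fixed, the standard lattice point bound shows that the number of choices for each $\alpha_i$ is
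$$\ll\prod_{l=1}^e\max(1,\lambda_l^{-1})\le\lambda_1^{-(j-1)}\lambda_j^{-(e-j+1)}\le Q.$$
Thus each $G$ accounts for $O(Y^\varepsilon Q^{n+1})$ points. The total in these dyadic ranges is
$$O(Y^{e+1+\varepsilon}Q^{n-e}).\tag{4}$$
This proves (a).

For (b), suppose that $\alpha$ lies on no rational line. Then $U=\sum_i\mathbb Q\alpha_i$ has dimension at least $3$, so $e\ge3$. Let $U^l$ be the span of the degree $l$ monomials in the $\alpha_i$.

The dimension of $U^l$ increases strictly until it reaches $e$. To see this, rescale $U$ to contain $1$. If then $U^l=U^{l+1}$, the space $U^l$ is a field containing $U$, so it equals $F$.

Hence $U^{e-2}=F$. So $\mathfrak a^{e-2}$ contains $e$ independent monomials, each bounded by $r_\sigma^{e-2}$ at $\sigma$. Taking their determinant gives
$$|\mathrm{disc}\,F|^{1/2}(N\mathfrak a)^{e-2}\le e!\prod_\sigma r_\sigma^{e-2}.$$
Therefore $|\mathrm{disc}\,F|\ll Y^{2e-4}$.

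By Lemma 6, only $O(Y^{e+1-\delta_0})$ forms $G$ can occur, for some $\delta_0>0$. This gives a power saving when $Q\le Y^{\delta_0/(2n+2)}$. For larger $Q$, the bound (4) gives a power saving because $n<e$. ∎

## 7. Proof of Theorem A

Put
$$m=\dim\mathrm{End}_d^N\ge5,\qquad Y=B^D,\qquad\omega=\max(m,D)+1.$$
For large $B$ we have
$$\#\mathcal E(D,B)\gg Y^\omega.\tag{5}$$
Indeed, a fixed field of degree $D$ supplies $\gg Y^{m+1}$ maps by Schanuel's theorem. A fixed rational line meeting $\mathrm{End}_d^N$ supplies $\gg Y^{D+1}$ maps, from the roots of primitive irreducible binary forms of degree $D$.

It therefore suffices to find $M$ such that
$$\sum_{f\in\mathcal E(D,B),\ p_D(f)>M}p_D(f)^k\ll Y^\omega.\tag{6}$$

Call a set of maps *negligible* if it has $O(Y^{\omega-\delta})$ elements for some fixed $\delta>0$. By (3), a negligible set contributes $O(Y^\omega)$ to (6). By Lemma 7(a), the maps with $[\mathbb Q(f):\mathbb Q]<D$ are negligible.

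Apply Proposition 5(b) with $\Lambda=\mathbb P^m$, taking $\varepsilon$ sufficiently small in terms of $m$ and $D$. We obtain $M$ such that all maps in (6) lie on $O(B^\varepsilon)$ hypersurfaces $W$ of bounded degree.

**Case $D<m$.** By the projection remark and Lemma 7(a), each $W$ contains $O(Y^{m+\varepsilon})$ of these maps. Since $\omega=m+1$, the union is negligible. This proves (6) in this case.

**Case $D\ge m$: maps on no rational line.** Let $f\in W$ lie on no rational line. Its Galois conjugates span a linear space of dimension at least $2$.

At least one of the $m+1$ projections in the projection remark maps this span onto a space of dimension at least $2$. This is automatic if the span has dimension at least $3$. If the span is a plane, choose a centre outside it. The image of $f$ in $\mathbb P^{m-1}$ then lies on no rational line.

Apply Lemma 7(b) to images of degree $D$, and Lemma 7(a) to images of smaller degree. Each $W$ contains $O(Y^{D+1-\delta})$ such maps, with $\delta>0$ depending only on $m$ and $D$. The union over all $W$ is negligible.

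**Case $D\ge m$: maps on rational lines.** Let $\ell$ be a rational line meeting $\mathrm{End}_d^N$. Choose a reduced basis $v_1,v_2$ of the corresponding primitive lattice in $\mathbb Z^{m+1}$, with $|v_1|\le|v_2|$.

Let $f\in\mathcal E(D,B)$ lie on $\ell$, with $[\mathbb Q(f):\mathbb Q]=D$. Write $f=[\beta_1v_1+\beta_2v_2]$ with $\beta_i\in\mathbb Q(f)$, and let $\mathfrak b=(\beta_1,\beta_2)$. Since the lattice is primitive and the basis is reduced,
$$H(f)^D\asymp\frac1{N\mathfrak b}\prod_\sigma\max\bigl(|\sigma\beta_1||v_1|,\ |\sigma\beta_2||v_2|\bigr).$$
The integral form
$$\frac1{N\mathfrak b}\prod_\sigma\bigl(\sigma(\beta_1)u+\sigma(\beta_2)v\bigr)$$
determines $f$ up to $D$ choices. Its coefficient of $u^iv^{D-i}$ is $O(Y|v_1|^{-i}|v_2|^{i-D})$.

The coefficient of $v^D$ is a nonzero integer. Hence $|v_2|\ll B$, and all the coefficient bounds are $\gg1$. It follows that only $O(B^{2(m+1)})$ lines occur, and that the number of such maps on $\ell$ is
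$$O\bigl(Y^{D+1}(|v_1||v_2|)^{-D(D+1)/2}\bigr).$$

Apply Proposition 5(b) to each $\ell$, with $\varepsilon=1/k$. Apart from $O(B)$ maps on each line, we have
$$p_D(f)^k\ll\|\ell\|\le|v_2|.$$
There are $O(B^{2m+3})$ excluded maps in total. They are negligible, because $D\ge m\ge5$ gives $2m+3<D(D+1)$.

The remaining maps contribute
$$\ll Y^{D+1}\Bigl(\sum_{0\ne v\in\mathbb Z^{m+1}}|v|^{1-D(D+1)/2}\Bigr)^2\ll Y^{D+1}.$$
The series converges because $D(D+1)/2-1>m+1$. This proves (6), and hence Theorem A. ∎

The estimates (5) and (6) also give Theorem A when $H$ is replaced by any height comparable to a positive power of $H$.
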